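\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\se}{\mathsf e}
\newcommand{\sU}{\mathsf U}
\newcommand{\sK}{\mathsf K}
\newcommand{\sD}{\mathsf D}
\newcommand{\bn}{\mathbf n}
\newcommand{\fc}{\mathfrak c_q}
\newcommand{\pl}{\xi^{\rm pl}}
\newcommand{\ssum}{{\sum}'}
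\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[The Hartree--Fock ground state of the dense electron gas]
{The Hartree--Fock ground state of the dense electron gas: exact
asymptotics and equidistribution of the Overhauser waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the effective variational problem that governs unrestricted
Hartree--Fock jellium in three dimensions at high density. In Hartree
units, with Fermi momentum $k$, the energy gained per particle by breaking
the symmetries of the Fermi sea is
\[
 D_{\rm HF}(k)=C_{\rm HF}\,k^2e^{-2\pi^{3/2}\sqrt k}\,(1+o(1)).
\]
The constant $C_{\rm HF}>0$ is an explicit multiple of the minimum of a
density-independent problem on two tangent planes of the Fermi sphere.
We also describe the optimal states. In every approximate minimizer, the
exchange energy of the symmetry-breaking Fourier components becomes
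uniformly distributed on the sphere $|K|=2k$, and at least of order
$e^{\pi^{3/2}\sqrt k}$ different waves are needed to carry it. Hence no
crystal is asymptotically optimal unless its period is exponentially
large. This confirms the many-wave picture suggested by Overhauser and by
Delyon, Bernu, Baguet, and Holzmann. In contrast, the Cs\'anyi--Arias
corrected Hartree--Fock functional breaks no symmetry at any density, so
Siedentop's asymptotic formula for it holds without restriction on the
states.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction: origins, known bounds, and the shape of the ground state}
Correlation energies are by definition measured from the Hartree--Fock
energy. For the electron gas this reference is almost always replaced by
the energy per particle of the filled Fermi sea,
\[
 e_{\rm FS}(k)=\frac3{10}k^2-\frac3{4\pi}k .
\]
The two are never equal. We determine their difference $D_{\rm HF}(k)$ as
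$k\to\infty$ and describe the states that produce it.

\subsection{From the Fermi sea to density waves}
Overhauser~\cite{O60,O62} found that the Fermi sea is unstable, at every
density, against a density wave whose wave vector has length close to
$2k$. One such wave alters only two small antipodal caps of the Fermi
sphere. Numerical minimization at intermediate densities produces crystals
built from a few waves~\cite{ZC,BDBH}. Following Overhauser, Delyon, Bernu,
Baguet, and Holzmann~\cite{DBBH} proposed that at high density many waves
might be spread around the sphere. Their number, their arrangement, and the
resulting energy were left undetermined.

\subsection{What was known about the energy gain}
The semi-analytic optimization of a single wave in~\cite{DBBH} gives a gain
of order $k^2e^{-3\pi^{3/2}\sqrt k}$. Gontier, Hainzl, and Lewin~\cite{GHL}
proved $D_{\rm HF}\le(1+o(1))k^2e^{-\sqrt{\pi k}}$ and singled out the true
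asymptotics as a difficult open problem. Recently Siedentop~\cite{S} solved
the corresponding problem for the corrected Hartree--Fock (CHF) functional
of Cs\'anyi and Arias~\cite{CA}, restricted to translation-invariant,
spin-symmetric states:
\begin{equation}\label{eq:CHF}
 D_{\rm CHF}(k)=12e^{-1/2-\pi^2/8}\,k^2e^{-\pi^{3/2}\sqrt k}\,(1+o(1)).
\end{equation}
That paper leaves open both the unrestricted Hartree--Fock problem and the
unrestricted CHF problem. We treat both. The Hartree--Fock problem is the
harder one, because its competitors have no prescribed symmetry and contain
exponentially many coupled waves.

\subsection{A variational reduction to two tangent planes}
Put $L=\frac12\pi^{3/2}\sqrt k$. In units of $k$, a wave occupies a cap of
width $w\asymp e^{-L}$ and opens a gap of order $\delta=w^2$. Its kinetic and
exchange energies are spread over all scales between $\delta$ and $w$, and
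they cancel to relative order $1/L$. A direct localization on the Fermi
sphere would destroy this cancellation. We therefore proceed in the other
order. First we eliminate the energies above $\Lambda\delta$, one wave vector
at a time. What remains is a weak interaction with an integrable kernel,
which can be localized and flattened. Conversely, any state of the flat
problem can be given a high-energy tail and copied around the sphere.
Equidistribution follows by perturbing the coupling in a cone of wave
vectors and using the scaling law of the flat problem.

Several ingredients come from earlier work. The relative energy is treated
as a two-body quadratic form as in~\cite{BBHS,GHL}. The reduction of a
logarithmic kernel to a Sturm--Liouville problem follows~\cite[Section~7]{S},
and the cosine profile of the tail appears in~\cite{DBBH}.
Lemma~\ref{lem:rumin} adapts Rumin's method~\cite{Rumin}; see
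also~\cite{FLLS}. The competition between the width of a cap and the
curvature of the Fermi surface is familiar from work on dense quark
matter~\cite{DGR,PRWZ}. The proof for CHF is modeled on the argument for
translation invariance in BCS theory~\cite{DGHL}.

Section~\ref{sec:setting} states the results. Sections~\ref{sec:coulomb}
and~\ref{sec:planar} contain the a priori estimates,
Sections~\ref{sec:lower} and~\ref{sec:trial} the two energy bounds, and
Section~\ref{sec:proofs} the conclusions. Section~\ref{sec:CHF} treats CHF,
and Section~\ref{sec:comparison} discusses the thermodynamic limit and the
scope of the results.

\section{Common setting and main results}\label{sec:setting}
We use Hartree units and fix the spin multiplicity $q\ge1$. An operator $G$
on $L^2(\R^3;\mathbb C^q)$ is \emph{periodic} if it commutes with the
translations of some lattice $\cL$, which may depend on $G$. We write
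\[
 G(x,x')=\sum_{K\in\cL^*}\int G_K(p)\,
 e^{i(p+K/2)\cdot x-i(p-K/2)\cdot x'}\frac{\mathrm dp}{(2\pi)^3}.
\]
We call the matrix-valued function $G_K$ the \emph{channel} $K$, and
$p\pm K/2$ its \emph{legs}. The matrices $G_K(p)$ are entries of the Bloch
matrices of $G$, so their operator norms are at most $\|G\|$. The trace
$\tau(G)=\int\tr G_0(p)\dd p$ is $(2\pi)^3$ times the trace per unit volume.
For self-adjoint $G$ and a Fourier multiplier $f\ge0$,
\begin{equation}\label{eq:parseval}
 \tau(fG^2)=\sum_K\int\frac{f(p+K/2)+f(p-K/2)}2\,|G_K(p)|^2\dd p,
\end{equation}
where $|\cdot|$ is the Hilbert--Schmidt norm in spin. Let $V$ be convolution
with $(2\pi^2|p|^2)^{-1}$, that is, multiplication by $|x|^{-1}$ in position
space. The exchange and Hartree terms are
\[
 X(G)=\sum_KX_K(G),\quad X_K(G)=\tfrac12\langle G_K,VG_K\rangle,\qquad
 H(G)=\sum_{K\ne0}\frac{\bigl|\int\tr G_K\dd p\bigr|^2}{4\pi^2|K|^2}.
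\]
A \emph{state} is a periodic operator $0\le\gamma\le1$ with
$\tau((1+p^2)\gamma)<\infty$. It has Fermi momentum $k$ if
$\tau(\gamma)=4\pi qk^3/3$. Define
\[
 \cE_{\rm HF}(\gamma)=\tfrac12\tau(p^2\gamma)+H(\gamma)-X(\gamma),\qquad
 e_{\rm HF}(k)=\inf_\gamma\frac{\cE_{\rm HF}(\gamma)}{\tau(\gamma)},\qquad
 D_{\rm HF}=e_{\rm FS}-e_{\rm HF}.
\]
The infimum runs over all lattices and all states with Fermi momentum $k$.
By Proposition~\ref{prop:torus}, it is the usual thermodynamic limit.

We now define the limiting \emph{planar problem}. Its Hilbert space consists
of two copies of $L^2(\R^3;\mathbb C^q)$, called the branches $+$ and $-$.
Momenta are written $(\eta,s)\in\R^2\times\R$, and the dispersion on the two
branches is
\[
 \pl=\pm s+\tfrac12|\eta|^2 .
\]
For large $\Lambda$ and $N\ge1$, the \emph{window} is the set where
$|\pl|\le\Lambda$ and $\eta\in[-N/2,N/2]^2$. A \emph{planar state} is a
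periodic operator $Q$ with both legs in the window and
$0\le\one_{\{\pl<0\}}+Q\le1$. Let $u_K$ be the channels of its $+-$ block and
put $\ell_K(\eta)=\int u_K(\eta,s)\dd s$. With $y=i\nabla_\eta$, set
\begin{equation}\label{eq:planar}
\begin{gathered}
 \cE_{\Lambda,N}(Q)=\tau(\pl Q)-2\sum_K\langle\ell_K,U\ell_K\rangle,\qquad
 U=\frac1{\log(\Lambda^2|y|^2+\Lambda^{1/2})},\\
 c(\Lambda,N)=-N^{-2}\inf_Q\cE_{\Lambda,N}(Q).
\end{gathered}
\end{equation}
The density does not occur in this problem. Below, $\gamma_{\rm E}$ is Euler's
constant.

\begin{theorem}[Exact Hartree--Fock asymptotics]\label{thm:main}
As $\Lambda\to\infty$, the quantities $\liminf_{N\to\infty}c(\Lambda,N)$ and
$\limsup_{N\to\infty}c(\Lambda,N)$ converge to the same number
$\fc\in(0,\infty)$, and
\[
 \boxed{\lim_{k\to\infty}\frac{D_{\rm HF}(k)}{k^2e^{-2\pi^{3/2}\sqrt k}}
 =\frac{24}q\exp\Bigl(-1-4\gamma_{\rm E}-\frac{3\pi^2}4\Bigr)\,\fc.}
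\]
\end{theorem}

Call states $\gamma_k$ with Fermi momentum $k$ \emph{approximate minimizers} if
their energy per particle is $e_{\rm HF}(k)+o(D_{\rm HF}(k))$. For $K\ne0$, let
$x_K=X_K(\gamma_k)/\tau(\gamma_k)$ be the exchange energy per particle carried
by the wave $K$.

\begin{theorem}[Equidistribution of the waves]\label{thm:waves}
For every family of approximate minimizers, the total
$x=\sum_{K\ne0}x_K$ equals $\pi^{3/2}\sqrt k\,D_{\rm HF}(k)(1+o(1))$, and
\[
 \boxed{\frac1x\sum_{K\ne0}x_K\,\delta_{K/2k}\ \rightharpoonup\
 \text{the uniform probability measure on }\mathbb S^2 .}
\]
Moreover, the following statements hold.
\begin{enumerate}
\item[(i)] If $R_k\to\infty$, the waves with
$\bigl||K|/2k-1\bigr|>R_ke^{-\pi^{3/2}\sqrt k}$ carry $o(x)$.
\item[(ii)] Any set of $o(e^{\pi^{3/2}\sqrt k})$ waves carries $o(x)$.
\item[(iii)] If the lattice of $\gamma_k$ is generated by vectors of length at
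most $d_k$, then $\liminf kd_k\,e^{-\pi^{3/2}\sqrt k/3}>0$.
\end{enumerate}
\end{theorem}

The CHF functional is
$\cE_{\rm CHF}(\gamma)=\cE_{\rm HF}(\gamma)-X(\sqrt{\gamma(1-\gamma)})$.

\begin{theorem}[No symmetry breaking for CHF]\label{thm:CHF}
For every $k>0$, the translation-invariant, spin-symmetric CHF minimizer is
the unique minimizer of $\cE_{\rm CHF}$ among all states with Fermi momentum
$k$. In particular, \eqref{eq:CHF} holds for the unrestricted problem.
\end{theorem}

\section{Coulomb estimates and a priori bounds}\label{sec:coulomb}
\subsection{The relative energy}
Through Section~\ref{sec:proofs}, momenta are measured in units of $k$. Put
\[
 \lambda=\frac1k,\quad L=\frac{\pi^{3/2}}2\sqrt k,\quad
 \omega=\frac\pi{2L},\quad \beta_0=\frac14+\frac{3\pi^2}{16},\quad
 w=2e^{-\gamma_{\rm E}-\beta_0-L},\quad \delta=w^2 .
\]
Note that $\omega^2=\lambda/\pi$. The energy becomes
$\cE(\gamma)=\frac12\tau(p^2\gamma)+\lambda H(\gamma)-\lambda X(\gamma)$, and the
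Fermi sea is $P=\one_{\{|p|<1\}}$. With
$\cG(\lambda)=\cE(P)-\inf\{\cE(\gamma):\tau(\gamma)=\tau(P)\}$ we have
$D_{\rm HF}=3k^2\cG/(4\pi q)$. The formula in Theorem~\ref{thm:main} thus reads
\begin{equation}\label{eq:target}
 \cG(\lambda)=(2\pi\fc+o(1))\,\delta^2 .
\end{equation}
Throughout, $k$ is large. Constants $C$ depend only on $q$, unless a subscript
indicates otherwise. The symbol $o(1)$ refers to $k\to\infty$ with the
auxiliary parameters fixed.

For a state $\gamma$ of any density put $Q=\gamma-P$. Expanding the exchange
term gives, with $\mu=\frac12-\frac\lambda\pi$,
\begin{equation}\label{eq:F}
 \cE(\gamma)-\cE(P)-\mu\tau(Q)=\cF(Q):=\tau(\xi Q)-\lambda X(Q)+\lambda H(Q).
\end{equation}
Here $\xi$ is the Hartree--Fock dispersion. With $\xi_0=(p^2-1)/2$ and
$\epsilon=|\xi_0|$,
\begin{equation}\label{eq:xi}
 \xi=\xi_0\Bigl(1+\frac{\omega^2}{|p|}\log\frac{|p|+1}{||p|-1|}\Bigr),\qquad
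 \epsilon\le|\xi|=\epsilon\Bigl(1+\omega^2\log_+\frac1\epsilon+O(\omega^2)\Bigr).
\end{equation}
Let $A_{\rm p}=(1-P)\gamma(1-P)$, $A_{\rm h}=P(1-\gamma)P$, and
$A=A_{\rm p}+A_{\rm h}$. Then $\tau(\xi Q)=\tau(|\xi|A)$, and $\gamma^2\le\gamma$
implies $Q^2\le A$. By \eqref{eq:parseval},
\[
 \tau(\xi Q)\ge\cT:=\tau(\epsilon A)\ge\sum_K\cT_K,\qquad
 \cT_K=\int e_K|Q_K|^2\dd p,
\]
where $e_K$ is the mean of $\epsilon$ over the two legs. If $|K|=2\kappa$ and the
third axis points along $K$, the legs have
$\xi_0=\frac12(p^2+\kappa^2-1)\pm\kappa p_3$. Hence
\[
 e_K(p)=\max\bigl\{\kappa|p_3|,\tfrac12|p^2+\kappa^2-1|\bigr\}.
\]
Since $Q^2\le1$, we also have
\begin{equation}\label{eq:pauli}
 \sum_K\int_{e_K\le E}|Q_K|^2\dd p\le\tau(\one_{\{\epsilon\le2E\}}Q^2)\le CE
 \qquad(0<E\le1).
\end{equation}
Call $K$ \emph{resonant} if $|\kappa-1|\le L^{-3/2}$. The subscripts $\cR$ and
$\cN$ denote sums over the resonant and the nonresonant channels.

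\subsection{Nonresonant channels}
Put $\nu=\delta^2$. Let $V^\nu$ and $X^\nu$ be $V$ and $X$ with $|x|^{-1}$ replaced
by $e^{-\nu|x|}/|x|$. Then $V\le V^\nu+\nu$.

\begin{lemma}[Exchange of a positive operator]\label{lem:rumin}
If $G$ is periodic and $0\le G\le\theta$, then
$X^\nu(G)\le CL\theta\,\tau(\epsilon G)$.
\end{lemma}
\begin{proof}
For $\alpha>0$ let $\chi_z(x)=e^{-\alpha^2|x-z|^2}$. We claim that
\[
 \|\one_{\{\epsilon<E\}}\chi_z\|^2\le b_\alpha E,\qquad
 b_\alpha=C/(\alpha+\alpha^2).
\]
This is trivial unless $E<(\alpha+\alpha^2)/8$. In that case Schur's test bounds
the left side by
$C\alpha^{-3}\sup_p\int_{\epsilon(p')<E}e^{-|p-p'|^2/8\alpha^2}\dd p'$.
For $\alpha\le1$ the domain is a shell of thickness $O(E)$, and the integral is
$O(E\alpha^2)$. For $\alpha\ge1$ the domain has volume $O(E\alpha)$.

If $f$ is a normalized eigenvector of $\chi_zG\chi_z$ with eigenvalue $a$, then
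\[
 \sqrt a=\|G^{1/2}\chi_zf\|\le\sqrt{\theta b_\alpha E}
 +\|G^{1/2}\one_{\{\epsilon\ge E\}}\chi_zf\|.
\]
Use $\int_0^\infty(\sqrt a-\sqrt{\theta b_\alpha E})_+^2\dd E=a^2/(6\theta b_\alpha)$
and sum over an eigenbasis:
\[
 \tr(\chi_zG\chi_z)^2\le6\theta b_\alpha\int_0^\infty
 \tr\bigl(\chi_z\one_{\{\epsilon\ge E\}}G\one_{\{\epsilon\ge E\}}\chi_z\bigr)\dd E .
\]
Average over $z$ in a period cell. We find that
$\iint|G(x,x')|^2e^{-\alpha^2|x-x'|^2}$, per unit volume, is at most
$C\theta b_\alpha\tau(\epsilon G)$. The lemma follows from
\[
 \frac{e^{-\nu|x|}}{|x|}=\frac2{\sqrt\pi}\int_0^\infty
 e^{-\alpha^2|x|^2-\nu^2/4\alpha^2}\dd\alpha,\qquad
 \int_0^\infty b_\alpha e^{-\nu^2/4\alpha^2}\dd\alpha\le CL .\qedhere
\]
\end{proof}

\begin{lemma}[Nonresonant exchange]\label{lem:nonres}
Every state satisfies
\[
 \lambda X_\cN(Q)\le CL^{-1/4}\cT_\cN+CL^{-3/2}\cT+C\delta^4 .
\]
\end{lemma}
\begin{proof}
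If $\kappa>1+L^{-3/2}$, then $e_K\ge p^2/2+L^{-3/2}$, and the hydrogen bound gives
$V\le L^{3/4}e_K$. This suffices, as $\lambda=O(L^{-2})$. In the other channels we
may replace $V$ by $V^\nu$, because $\nu\tau(Q^2)\le\cT+C\nu^2$.

Let $0<\kappa<1-L^{-3/2}$ and $R^2=1-\kappa^2\ge L^{-3/2}$. Write
\[
 \bigl(\tfrac12(p^2-R^2),\,\kappa p_3\bigr)=\varrho\,(-\sin\vartheta,\cos\vartheta),
 \qquad\varrho\in\R,\quad|\vartheta|<\pi/2 .
\]
The level sets of $\vartheta$ lie on spheres $S_\vartheta$ of radius
$r_\vartheta=(R^2+\kappa^2\tan^2\vartheta)^{1/2}$. Moreover,
$|\nabla\vartheta|=r_\vartheta\cos\vartheta/|\varrho|$ and $|\varrho|\le\sqrt2e_K$.
By the coarea formula,
\[
 \int\frac{\mathrm dp'}{(|p-p'|^2+\nu^2)\,e_K(p')}
 \le\sqrt2\int\frac{\mathrm d\vartheta}{r_\vartheta\cos\vartheta}
 \int_{S_\vartheta}\frac{\mathrm dS(p')}{|p-p'|^2+\nu^2}.
\]
The inner integral is at most $C\log(2+r_\vartheta/\nu)\le C(L-\log\cos\vartheta)$.
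We have $r_\vartheta\cos\vartheta\ge\min\{R,\kappa\}$. The legs are on opposite sides
of the Fermi sphere exactly when $|\vartheta|<\pi/4$, and there
$r_\vartheta\cos\vartheta\ge R/\sqrt2$. Schur's test therefore gives
$V^\nu\le CL^{7/4}e_K$ in two cases: on all functions if $\kappa\ge1/4$, and for
every $\kappa$ on functions supported in $|\vartheta|<\pi/4$. The second case covers
the off-diagonal block of $Q$ with respect to $P$, which has no channel $K=0$.

It remains to bound the channels $|K|<1/2$ of $A_{\rm p}$ and $A_{\rm h}$. Let
$\phi(K)$ be the fraction of a ball of radius $1/2$ covered by its translate by $K$.
This function is positive definite, vanishes for $|K|\ge1$, and is at least $5/16$
for $|K|\le1/2$. The operator $G$ with channels $\phi(K)(A_{\rm p})_K$ is an average
of translates of $A_{\rm p}$. Thus $0\le G\le1$ and $\tau(\epsilon G)\le\cT$, while
\eqref{eq:parseval} gives $\tau(\epsilon G^2)\le\cT_\cN$. With $\theta=L^{-1/2}$,
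apply Lemma~\ref{lem:rumin} separately to $\min\{G,\theta\}\le G$ and to
$(G-\theta)_+\le G^2/\theta$. This yields
\[
 \lambda X^\nu(G)\le CL^{-3/2}\cT+CL^{-1/2}\cT_\cN .
\]
The same argument applies to $A_{\rm h}$. The triangle inequality for
$(X^\nu)^{1/2}$ completes the proof.
\end{proof}

\subsection{Resonant channels}
For resonant $K$, with the third axis along $K$, put
\[
 u_K(\eta,s)=Q_K(w\eta,\delta s),\qquad\sigma=\frac{\kappa^2-1}\delta,\qquad
 \se=\max\bigl\{|s|,\tfrac12\bigl||\eta|^2+\sigma+\delta s^2\bigr|\bigr\}.
\]
Let $\hat u(y,s)$ be the unitary Fourier transform in $\eta$. Then
$e_K=(1+O(L^{-3/2}))\,\delta\se$ and $\mathrm dp=\delta^2\dd\eta\dd s$. The Fourier
transform of $(z^2+r^2)^{-1/2}$ is expressed by the Macdonald function $\sK_0$, and so
\begin{equation}\label{eq:fibre}
 \lambda X_K(Q)=\delta^3\int\cV_{|y|}[\hat u_K(y,\cdot)]\dd y,\qquad
 \cV_r[f]=\frac{\omega^2}2\iint\sK_0(rw|s-s'|)\overline{f(s)}f(s')\dd s\dd s'.
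\end{equation}
The form $\cV_r$ is positive and decreases with $r$, as is seen in position space.
Spin indices are summed and will be suppressed. We write
$\ssum=\delta\sum_{K\in\cR}$.

For $n>0$ we use the weight $h_n(s)=\max\{n,|s|-2n^{1/10}|s|^{9/10}\}$. It is
nondecreasing in $|s|$ and satisfies
\begin{equation}\label{eq:h}
\begin{gathered}
 C^{-1}(|s|+n)\le h_n(s)\le|s|+n,\qquad h_{1+b}\le h_1+b\quad(b\ge0),\\
 \frac1{h_n(s)}\le\frac{\one_{\{|s|>n\}}}{|s|}
 +\frac Cn\Bigl(1+\frac{|s|}n\Bigr)^{-11/10}.
\end{gathered}
\end{equation}

\begin{lemma}[The logarithmic kernel]\label{lem:kernel}
Put $S=e^{L+\beta_0}/r$ and $F(\varrho)=\int_{|s|<\varrho}f\dd s$. For all $r,n>0$,
\begin{equation}\label{eq:kernel}
 \Bigl|\cV_r[f]-\frac{\omega^2}2\int_0^S|F|^2\frac{\mathrm d\varrho}\varrho\Bigr|
 \le C\omega^2\Bigl(1+\log_+\frac Sn\Bigr)^{1/2}\int(|s|+n)|f|^2\dd s .
\end{equation}
There is a constant $b$ such that, for all $r>0$,
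\begin{equation}\label{eq:crude}
 \cV_r[f]\le(1-4/L)\int h_{1+b/r}|f|^2\dd s .
\end{equation}
\end{lemma}
\begin{proof}
Let $M=\max\{|s|,|s'|\}$. The form $\int_0^S|F|^2\dd\varrho/\varrho$ has kernel
$\log_+(S/M)$. We have $rw=2e^{-\gamma_{\rm E}}/S$, $|z\sK_0'(z)|\le1$, and
$\sK_0(2e^{-\gamma_{\rm E}}z)=\log_+(1/z)+O(\min\{z,1/z\})$. Hence
\[
 \Bigl|\sK_0(rw|s-s'|)-\log_+\frac SM\Bigr|
 \le\Bigl|\log\frac{|s-s'|}M\Bigr|+C\min\Bigl\{\frac MS,\frac SM\Bigr\}.
\]
The integral of the first term against $\mathrm ds'/|s'|$ is finite and independent
of $s$, so Schur's test applies. After division by $(|s|+n)^{1/2}(|s'|+n)^{1/2}$, the
second term has squared Hilbert--Schmidt norm at most $C(1+\log_+(S/n))$. This proves
\eqref{eq:kernel}.

Now take $n=1+b/r$ with $b\ge e^{\beta_0}$, so that
$\log_+(S/n)\le L':=L+\beta_0-\log b\le L$. For a unit vector
$\phi\in L^2((0,S),\mathrm d\varrho/\varrho)$ put
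$\Phi(s)=\int_{|s|}^S\phi\dd\varrho/\varrho$. Then
$\int\phi F\dd\varrho/\varrho=\int_{|s|<S}\Phi f\dd s$ and $|\Phi|^2\le\log(S/|s|)$.
Wirtinger's inequality in the variable $\log(S/|s|)$ and \eqref{eq:h} give
\[
 \int_{|s|<S}\frac{|\Phi|^2}{h_n}\dd s\le2\Bigl(\frac{2L'}\pi\Bigr)^2+CL .
\]
By Schwarz's inequality and \eqref{eq:kernel},
$\cV_r[f]\le(L'^2/L^2+C/L)\int h_n|f|^2$, with $C$ independent of $b$. Choose $b$
large.
\end{proof}

\begin{lemma}[Transverse uncertainty]\label{lem:hardy}
Let $\se=\max\{|s|,\frac12||\eta|^2+c(s)|\}$ with any real measurable function $c$.
For $0<\beta<2$ and $b>0$,
\begin{align}
 \int|y|^{-\beta}|\hat u|^2&\le C_\beta\int\se^{\beta/2}|u|^2,\label{eq:hardy}\\
 \int h_{1+b/|y|}(s)|\hat u|^2
 &\le\int\bigl(\se-\se^{9/10}+C_b\one_{\{\se\le C_b\}}\bigr)|u|^2 .\label{eq:trans}
\end{align}
\end{lemma}
\begin{proof}
Fix $s$, and let $u_j$ be the part of $u$ on $\{4^{j-1}<\se\le4^j\}$. This set has area
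at most $4\pi4^j$. The norm of $\hat u_j$ on $\{2^{-i-1}<|y|\le2^{-i}\}$ is therefore
at most $C\min\{1,2^{j-i}\}\|u_j\|_2$. The sequence $2^{m\beta/2}\min\{1,2^{-m}\}$ is
summable over $m\in\mathbb Z$, so Young's inequality gives \eqref{eq:hardy}. By
\eqref{eq:h} and the case $\beta=1$, the left side of \eqref{eq:trans} is at most
$\int(h_1(\se)+Cb\,\se^{1/2})|u|^2$. For large $\se$ this weight is below
$\se-\se^{9/10}$.
\end{proof}

\begin{proposition}[A priori bounds]\label{prop:apriori}
Every state satisfies $\cF(Q)\ge-C\delta^2$. If $\cF(Q)\le0$, then
\[
 \ssum\int(1+\se)^{9/10}|u_K|^2\le C,\qquad\ssum\int\se|u_K|^2\le CL,
\]
and $\lambda X(Q)\le CL\delta^2$, $\lambda X_\cN(Q)\le CL^{-1/4}\delta^2$.
\end{proposition}
\begin{proof}
By \eqref{eq:fibre}, \eqref{eq:crude}, \eqref{eq:trans}, and \eqref{eq:pauli},
\[
 \lambda X_\cR(Q)\le(1-3/L)\cT_\cR-\tfrac12\delta^2\ssum\int\se^{9/10}|u_K|^2+C\delta^2 .
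\]
Together with Lemma~\ref{lem:nonres} and $\cT\ge\cT_\cR+\cT_\cN$, this gives
\[
 \cF(Q)\ge\frac\cT L+\frac{\cT_\cN}2+\frac{\delta^2}2\ssum\int\se^{9/10}|u_K|^2-C\delta^2 .
\]
All assertions follow from these two inequalities, \eqref{eq:pauli}, and
Lemma~\ref{lem:nonres}.
\end{proof}

\section{The planar problem}\label{sec:planar}
\subsection{Scaling and coercivity}
For $|t|\le1$ let $\cE^t_{\Lambda,N}$ be the functional \eqref{eq:planar} with $U$
replaced by
\[
 U_t=1/\log\bigl(\Lambda^2e^{-t}|y|^2+(\Lambda e^{-t})^{1/2}\bigr).
\]
The substitution $(\eta,s)\mapsto(e^{t/2}\eta,e^ts)$ multiplies both terms of the
energy by $e^{3t}$ and shows that
\begin{equation}\label{eq:scaling}
 \inf\cE^t_{\Lambda,N}=-e^{2t}N^2c(\Lambda e^{-t},Ne^{-t/2}).
\end{equation}
Write $1/U_t=a_0+\log(1+a_1|y|^2)$ with $a_0=\frac12(\log\Lambda-t)$. Then
\[
 U_t=\int_0^\infty e^{-\beta a_1|y|^2}m(\beta)\frac{\mathrm d\beta}\beta,\qquad
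 m(\beta)=\int_0^\infty e^{-\theta a_0}\frac{\beta^\theta e^{-\beta}}{\Gamma(\theta)}\dd\theta
 \le\frac1{a_0^2},
\]
because $\beta^\theta e^{-\beta}\le\Gamma(\theta+1)$. Consequently $U_t$ is convolution
in $\eta$ with a positive, radially decreasing function $\sU_t$, and
\begin{equation}\label{eq:U}
 \int\sU_t=\frac1{a_0},\qquad\sU_t(\zeta)\le\frac1{\pi a_0^2|\zeta|^2}.
\end{equation}

In the planar channel $K=(K_\perp,K_3)$ of the $+-$ block, the legs have energies
\begin{equation}\label{eq:legs}
 \tfrac12(|\eta|^2+\sigma)\pm\bar s,\qquad
 \sigma=K_3+\tfrac14|K_\perp|^2,\quad\bar s=s+\tfrac12\eta\cdot K_\perp .
\end{equation}
Replacing $s$ by $\bar s$ does not change $\ell_K$. The next lemma thus applies both to
planar channels and to resonant channels on the sphere.

\begin{lemma}[Estimates below the cutoff]\label{lem:core}
Let $\sigma\in\R$, $v=\frac12||\eta|^2+\sigma|$, and $\se_0=\max\{|s|,v\}$. Let $u$ be
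supported in $\{\se_0\le2\Lambda\}$ and put $\ell=\int u\dd s$. For large $\Lambda$,
\begin{align}
 \langle\ell,U_t\ell\rangle&\le\Bigl(1-\frac1{\log\Lambda}\Bigr)\int\se_0|u|^2
 +C\int_{\se_0\le C}|u|^2,\label{eq:core-a}\\
 \|\ell\|_2^2&\le C\log\Lambda\int(1+\se_0)|u|^2,\label{eq:core-b}\\
 \int\log\Bigl(1+\frac v\Lambda\Bigr)|U_t\ell|^2\dd\eta
 &\le\frac C{\log^2\Lambda}\int(1+\se_0)|u|^2 .\label{eq:core-c}
\end{align}
The last bound also holds if $\sU_t$ is cut off outside a disk centered at the origin.
\end{lemma}
\begin{proof}
Put $n=1+b/|y|$. By Schwarz's inequality and \eqref{eq:h},
\[
 |\hat\ell(y)|^2\le I\int h_n|\hat u|^2\dd s,\qquad I=2\log_+(\Lambda/n)+C .
\]
We have $1/U_t\ge\max\{2\log(\Lambda|y|),\frac12\log\Lambda\}-1$. For a large constant
$b$ and large $\Lambda$, it follows that $1/U_t\ge I+4$ and $I\le3\log\Lambda$. Thus
$IU_t\le1-1/\log\Lambda$, and \eqref{eq:trans} gives \eqref{eq:core-a}. The bound
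\eqref{eq:core-b} is Schwarz's inequality.

Let $\chi=(\log(1+v/\Lambda))^{1/2}$ and write
$\chi U_t\ell=U_t\chi\ell+[\chi,U_t]\ell$. Since $\|\chi\ell\|_2^2\le4\int v|u|^2$ and
$\|U_t\|\le C/\log\Lambda$, the first term obeys \eqref{eq:core-c}. By \eqref{eq:U}, the
kernel of the commutator is bounded by
$C(\log\Lambda)^{-2}|\chi(\eta)-\chi(\eta')|\,|\eta-\eta'|^{-2}$. The integral of
$|\eta-\eta'|^{-2}$ over the angle between $\eta$ and $\eta'$ is
$2\pi/||\eta|^2-|\eta'|^2|$. Apply Young's inequality on the circle, followed by the
Hilbert--Schmidt bound in the variable $z=(|\eta|^2+\sigma)/2\Lambda$:
\[
 \|[\chi,U_t]\one_{\{v\le2\Lambda\}}\|^2\le\frac C{\log^4\Lambda}
 \int_{-2}^2\!\int_\R\frac{\bigl(\sqrt{\log(1+|z|)}-\sqrt{\log(1+|z'|)}\bigr)^2}{(z-z')^2}
 \dd z\dd z' .
\]
The double integral is finite. Now use \eqref{eq:core-b}. The argument is unchanged for
the truncated kernel.
\end{proof}

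For a planar state, $2\sum_K\int\se_0|u_K|^2\le\tau(\pl Q)$ and
$\sum_K\int_{\se_0\le C}|u_K|^2\le CN^2$, exactly as on the sphere. Hence
\begin{equation}\label{eq:planar-coercive}
 \cE_{\Lambda,N}(Q)\ge\frac{\tau(\pl Q)}{\log\Lambda}-CN^2 .
\end{equation}

We shall complete off-diagonal entries to states by means of $a(z)=z+4z^2$. For
$0\le u\le1/2$ one has $a(u^2)(1-a(u^2))\ge u^2$, and therefore
\begin{equation}\label{eq:block}
 0\le\begin{pmatrix}a(u^2)&u\\u&1-a(u^2)\end{pmatrix}\le1 .
\end{equation}

\begin{lemma}[The planar energy is negative]\label{lem:positive}
For all large $\Lambda$ and $N$, we have $C^{-1}\le c(\Lambda,N)\le C$.
\end{lemma}
\begin{proof}
The upper bound is \eqref{eq:planar-coercive}. Fix a small rational $\varepsilon$. For
each $\eta_0\in3\varepsilon\mathbb Z^2$ whose $\varepsilon$-disk lies in $[-N/2,N/2]^2$,
take $K=(2\eta_0,-|\eta_0|^2)$, so that $\sigma=0$. In one spin component set
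\[
 u_K=\frac{\varepsilon^2}{2|\bar s|}\quad\text{for }|\eta|<\varepsilon,\
 \varepsilon^2<|\bar s|<\Lambda/2,
\]
and $u_K=0$ elsewhere. The two legs have energies of opposite signs, and different $K$
use disjoint legs. Thus \eqref{eq:block} defines a planar state. With
$I=\log(\Lambda/2\varepsilon^2)$, we have $\ell_K=\varepsilon^2I\one_{\{|\eta|<\varepsilon\}}$.
The mean of $1/U$ in this function is at most
$2\log(\Lambda/\varepsilon)+C\le2I-2\log(1/\varepsilon)+C$. By Jensen's inequality, each
wave contributes at most
\[
 \frac{\pi\varepsilon^6}2\Bigl[2I+1-\frac{4I^2}{2I-2\log(1/\varepsilon)+C}\Bigr]
 \le\frac{\pi\varepsilon^6}2\Bigl[C-2\log\frac1\varepsilon\Bigr].
\]
This is negative for small $\varepsilon$, uniformly in $\Lambda$. The number of waves is of
order $N^2/\varepsilon^2$.
\end{proof}

\subsection{Stability and coverings of the sphere}
\begin{lemma}[Stability]\label{lem:stable}
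Fix $\Lambda,N,t$ and a bounded set $Z$ of momenta on the two branches. Let $\xi'$ be a
function with $|\xi'-\pl|\le\theta$ on $Z$. Let $Q$ be periodic with
$0\le\one_{\{\xi'<0\}}+Q\le1$. Assume that its legs lie in a subset of $Z$ whose part
outside the window has measure at most $\theta$. For $K$ in some set $\mathcal S$, let
$\pi_K:\R^3\to\R^2$ be a linear map within $\theta$ of $(\eta,s)\mapsto\eta$. Then there is
a planar state $\widetilde Q$ with the same lattice such that
\[
 \cE^t_{\Lambda,N}(\widetilde Q)\le\tau(\xi'Q)
 -2\sum_{K\in\mathcal S}\iint\sU_t(\pi_K(p-p'))\overline{u_K(p)}u_K(p')\dd p\dd p'
 +\varepsilon(\theta),
\]
where $\varepsilon(\theta)\to0$ as $\theta\to0$, uniformly in all the other data.
\end{lemma}
\begin{proof}
Compress $Q$ to the part of the window where $\one_{\{\xi'<0\}}=\one_{\{\pl<0\}}$. The
result is a planar state. The removed set of legs has measure $O(\theta)$ and $Q^2\le1$.
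Hence the kinetic term changes by $O(\theta)$, and
$\sum_K\|u_K-\widetilde u_K\|_2^2=O(\theta)$, while $\sum_K\|u_K\|_2^2$ is bounded. On
functions with support in a fixed bounded set, Schur's test shows that the interaction
form is bounded. It also bounds the effect of replacing $\pi_K$ by $\eta$ by
\[
 \int_{|s|\le C_Z}\int|\sU_t(\pi_K(\eta,s))-\sU_t(\eta)|\dd\eta\dd s .
\]
This tends to zero because $\sU_t\in L^1$. The channels outside $\mathcal S$ only lower the
left side.
\end{proof}

We draw a first consequence. Conjugate a planar state by the shear
$(\eta,s)\mapsto(\eta+(\theta s,0),s)$ and apply the lemma. For all but countably many
$\theta$, the new dual lattice has no nonzero vector with $K_\perp=0$. We call such
lattices \emph{generic}. The infimum in \eqref{eq:planar} may thus be restricted to generic
lattices.

A \emph{covering of side $N$} consists of unit vectors $\bn_1,\dots,\bn_J$ and orthonormal
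frames $(\mathbf a_j,\mathbf b_j,\bn_j)$ with the following properties. Put
\[
 M_j(\eta,s)=w\eta_1\mathbf a_j+w\eta_2\mathbf b_j+\delta s\,\bn_j .
\]
The $2J$ boxes $\pm\bn_j+M_j([-N/2,N/2]^2\times[-1/w,1/w])$ are disjoint, and
$JN^2\delta\to2\pi$ as $k\to\infty$. To obtain one, divide a hemisphere into small, almost
flat pieces and place a square grid of mesh $(1+o(1))Nw$ in each. We call the two boxes with
the same $j$ a \emph{patch}. On a patch,
\begin{equation}\label{eq:flat}
 \xi_0\bigl(\pm\bn_j+M_j(\eta,s)\bigr)=\delta\bigl(\pl+\tfrac12\delta s^2\bigr).
\end{equation}

\section{The lower bound on the energy}\label{sec:lower}
We prove the lower bound with a perturbed coupling, as needed for Theorem~\ref{thm:waves}.
Let $\cC=-\cC\subset\mathbb S^2$ be a Borel set with boundary of measure zero, and let $|\cC|$
be its normalized area. Fix $|t|\le1$ and a sequence $R_k\to\infty$. Let $t_K\in[-1,1]$ be
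numbers such that $t_K=t\one_\cC(K/|K|)$ for all resonant $K$ with $|\sigma|\le R_k$, apart
from $o(1/\delta)$ exceptions. Define
\[
 \cF^t(Q)=\cF(Q)-\frac\lambda L\sum_Kt_KX_K(Q).
\]

\begin{proposition}[Reduction to the planar problem]\label{prop:lower}
For every family of states with $\cF(Q)\le0$, all large $\Lambda$, and all large $N$,
\[
 \liminf_{k\to\infty}\frac{\cF^t(Q)}{\delta^2}\ge
 -2\pi\Bigl[(1-|\cC|)\,c(\Lambda,N)+|\cC|\,e^{2t}c(\Lambda e^{-t},Ne^{-t/2})\Bigr]
 -\frac C{\log\Lambda}-\frac{C_\Lambda}N .
\]
\end{proposition}

\subsection{The spectral threshold}
Put
\[
 W(s)=|s|\Bigl(1+\omega^2\log_+\frac1{\delta|s|}\Bigr),\qquad\Theta=\Lambda^{6/5},\qquad
 \frac1{U_t^\Theta}=\frac1{U_t}+2\log\frac\Theta\Lambda .
\]

\begin{lemma}[Elimination of the high energies]\label{lem:sharp}
Uniformly in $|t|\le1$, $r=|y|>0$, and $f$,
\begin{multline*}
 \Bigl(1+\frac tL\Bigr)\cV_r[f]\le\int_{|s|>\Theta}W|f|^2+U_t^\Theta|F(\Theta)|^2\\
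 +C\Lambda^{-3/20}r^{-9/5}\int|f|^2+o(1)\int\Bigl(1+\frac{|s|}L\Bigr)|f|^2 .
\end{multline*}
\end{lemma}
\begin{proof}
Let $r_0=\Lambda^{-3/4}$, so that $\Theta r_0^{9/5}=\Lambda^{-3/20}$. For $r\le r_0$,
\eqref{eq:crude} bounds the left side by $\int(|s|+1+b/r)|f|^2$. The claim follows because
$\Theta+1+b/r\le C\Lambda^{-3/20}r^{-9/5}$.

Next let $r_0\le r\le r_1$ with $r_1$ fixed. Apply \eqref{eq:kernel} with $n=1$. Its error,
and the part $\varrho<\Theta$ of its main term, belong to the $o(1)$ term. Put
$x=\log(\varrho/\Theta)$, which ranges over $[0,L_1]$ with $L_1=L+\beta_0-\log(\Theta r)$.
Since $|f(\varrho)|^2+|f(-\varrho)|^2\ge\frac12|F'(\varrho)|^2$, it remains to bound from below
\begin{equation}\label{eq:SL}
 \frac12\int_0^{L_1}\Bigl(\mathsf p|\dot F|^2-\omega^2\Bigl(1+\frac tL\Bigr)|F|^2\Bigr)\dd x,
 \qquad\mathsf p=\frac{W(\varrho)}\varrho=1+\omega^2(2L-x+O(1)).
\end{equation}
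Let $Y$ solve $(\mathsf p\dot Y)^\cdot+\omega^2(1+t/L)Y=0$ with $Y(L_1)=1$, $\dot Y(L_1)=0$. In
the variable $x/L$, this is a perturbation of size $O(1/L)$ of an equation with constant
coefficients. With $Y_0=\sin\omega x$ we therefore have $Y=Y_0+O(L^{-1})$ and
$\dot Y=\dot Y_0+O(L^{-2})$. Test the equation against $Y_0$:
\begin{align*}
 \omega Y(0)&=\omega\cos\omega L_1+\int_0^{L_1}(\mathsf p-1)\dot Y\dot Y_0\dd x
 -\frac{\omega^2t}L\int_0^{L_1}YY_0\dd x\\
 &=\omega^2\Bigl(L-L_1+\beta_0-\frac t2+O(L^{-1})\Bigr).
\end{align*}
Here we used
\begin{equation}\label{eq:beta}
 \omega^2\int_0^L(2L-x)\cos^2\omega x\dd x=\beta_0 .
\end{equation}
Thus $Y(0)=\frac\omega2(\mathsf g+O(L^{-1}))$ with $\mathsf g=2\log(\Theta r)-t\ge1$. In
particular $Y>0$ on $[0,L_1]$. The substitution $F=Y\cdot(F/Y)$ shows that \eqref{eq:SL} is at
least
\[
 -\frac{\mathsf p(0)\dot Y(0)}{2Y(0)}|F(\Theta)|^2
 =-\bigl(\mathsf g^{-1}+O(L^{-1})\bigr)|F(\Theta)|^2 .
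\]
To conclude, use $|F(\Theta)|^2\le2\Theta\int|f|^2$ and
$\mathsf g^{-1}-U_t^\Theta\le C(r_0/r)^2\le C(r_0/r)^{9/5}$.

For $r>r_1$ use $\cV_r\le\cV_{r_1}$. The resulting error is at most
$2\Theta\,\mathsf g(r_1)^{-1}\int|f|^2$. Finally let $r_1\to\infty$ slowly with $k$.
\end{proof}

\subsection{Reduction to the Fermi shell}
Let $\Pi=\one_{\{\epsilon\le\Lambda\delta\}}$. The compression $\Pi Q\Pi$ is again the
difference of a state and $P$. Denote its rescaled resonant channels by $u^\Lambda_K$, and put
$\ell_K=\int u^\Lambda_K\dd s$ and $\cT^\Lambda=\delta^{-2}\tau(\epsilon\Pi A)$. We claim that
\begin{equation}\label{eq:shell}
 \delta^{-2}\cF^t(Q)\ge\cT^\Lambda-\ssum\langle\ell_K,U_{t_K}\ell_K\rangle
 -\frac C{\log\Lambda}-o(1).
\end{equation}

From $A\ge Q^2$ we get
$\tau(\xi Q)\ge\delta^2\cT^\Lambda+\tau((|\xi|-\epsilon\Pi)Q^2)$. Expand the last term by
\eqref{eq:parseval} and keep only the resonant channels. The values of $\epsilon/\delta$ on the
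two legs are
\[
 \epsilon_{1,2}=\bigl|\tfrac12(|\eta|^2+\sigma+\delta s^2)\pm\kappa s\bigr| .
\]
The weight of $|u_K|^2$ is always at least
$\mathsf m=\frac12\sum_i\epsilon_i\one_{\{\epsilon_i>\Lambda\}}$. For $|s|>\Theta$ it is also at
least $W(s)-CL^{-3/2}\se-\Lambda$. This follows from \eqref{eq:xi}, the bound
$\epsilon_i\le2e_K/\delta$, and the monotonicity of $W$. By Proposition~\ref{prop:apriori},
\[
 \ssum\int_{|s|>\Theta}(L^{-3/2}\se+\Lambda)|u_K|^2\le C\Lambda\Theta^{-9/10}+o(1).
\]
Discard $H\ge0$ and insert Lemma~\ref{lem:sharp} into \eqref{eq:fibre}. The errors in that lemma
are controlled by \eqref{eq:hardy} with $\beta=9/5$ and Proposition~\ref{prop:apriori}. The
nonresonant exchange is $o(\delta^2)$. With $\ell_K^\Theta=\int_{|s|<\Theta}u_K\dd s$, we arrive at
\begin{equation}\label{eq:theta}
 \delta^{-2}\cF^t(Q)\ge\cT^\Lambda+\ssum\Bigl[\int_{|s|<\Theta}\mathsf m|u_K|^2
 -\langle\ell^\Theta_K,U^\Theta_{t_K}\ell^\Theta_K\rangle\Bigr]-C\Lambda^{-2/25}-o(1).
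\end{equation}

Fix $K$, and omit the indices $K$ and $t_K$. The difference $\ell^\Theta-\ell$ is the integral of
$u$ over $Z_\eta=\{s:|s|<\Theta,\ \max_i\epsilon_i>\Lambda\}$. Let $v=\frac12||\eta|^2+\sigma|$.
The part of $Z_\eta$ where only one $\epsilon_i$ exceeds $\Lambda$ has measure at most
$C\min\{v,\Lambda\}+o(1)$, and there $\mathsf m\ge\Lambda/2$. Where both exceed $\Lambda$, we have
$\mathsf m\ge\max\{\kappa|s|,\Lambda\}$, and $\kappa|s|\le\Lambda$ is possible only if
$v\ge\Lambda/2$. Consequently
\[
 \int_{Z_\eta}\frac{\mathrm ds}{\mathsf m}\le2\log\frac\Theta\Lambda+\psi(\eta),\qquad
 \psi=C\min\Bigl\{\frac v\Lambda,1\Bigr\}+o(1).
\]
With $\Delta=U^\Theta\ell^\Theta$, write
$-\langle\ell^\Theta,U^\Theta\ell^\Theta\rangle
=-2\re\langle\Delta,\ell^\Theta\rangle+\langle\Delta,(U^\Theta)^{-1}\Delta\rangle$.
Complete the square pointwise on $Z_\eta$. The bracket in \eqref{eq:theta} is then at least
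\begin{align*}
 -2\re\langle\Delta,\ell\rangle+\langle\Delta,(U^{-1}-\psi)\Delta\rangle
 &\ge-\langle\ell,(U^{-1}-\psi)^{-1}\ell\rangle\\
 &\ge-\langle\ell,U\ell\rangle-2\langle U\ell,\psi U\ell\rangle .
\end{align*}
The last step uses $\|U\|\,\|\psi\|_\infty\le1/2$.

On the support of $u^\Lambda$ we have $\se_0=e_K/\delta+o(1)$. By \eqref{eq:parseval} and
\eqref{eq:pauli} for $\Pi Q\Pi$, it follows that
$\ssum\int\se_0|u_K^\Lambda|^2\le\cT^\Lambda+o(1)$ and
$\ssum\int|u_K^\Lambda|^2\le\cT^\Lambda+C$. Lemma~\ref{lem:core} now gives
\begin{align*}
 \ssum\langle U\ell,\psi U\ell\rangle&\le\frac{C(1+\cT^\Lambda)}{\log^2\Lambda}+o(1),\\
 \ssum\langle\ell,U\ell\rangle&\le\Bigl(1-\frac1{\log\Lambda}\Bigr)\cT^\Lambda+C .
\end{align*}
Proposition~\ref{prop:apriori} shows that $\cF^t(Q)\le C\delta^2$. Inserting the last two bounds
into \eqref{eq:theta}, we find $\cT^\Lambda\le C\log\Lambda$. The first of them then yields
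\eqref{eq:shell}.

\subsection{Localization on the Fermi sphere}
\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We discard a small part of the sum in \eqref{eq:shell}. Note that
\[
 \langle\ell_K,U_{t_K}\ell_K\rangle\le C_\Lambda\|u_K^\Lambda\|_2^2,\qquad
 \|u_K^\Lambda\|_2^2\le C_\Lambda,\qquad\ssum\|u_K^\Lambda\|_2^2\le C_\Lambda .
\]
The exceptional channels and their negatives therefore contribute $o(1)$. Channels with
$\sigma>3\Lambda$ vanish. If $\sigma$ is large and negative, $\ell_K$ is supported in an annulus of
width $O(\Lambda|\sigma|^{-1/2})$. As $\sigma\to-\infty$, the integral of $\sU_t(\eta-\cdot)$ over
this annulus tends to zero, uniformly in $\eta$ and $|t|\le1$. By Schur's test there is
$\sigma_0=\sigma_0(\Lambda)$ such that the channels with $|\sigma|>\sigma_0$ contribute at most
$1/\log\Lambda$. In the remaining channels, the legs of $u^\Lambda_K$ lie within $C_\Lambda w$ of
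$\pm K/|K|$, and $t_K=t\one_\cC(K/|K|)$.

Take a covering of side $N$ and apply a Haar-distributed rotation to it. A given remaining channel
has its legs in the two boxes of one patch with probability at least $1-C_\Lambda/N-o(1)$. Fix a
rotation for which the other channels contribute at most $C_\Lambda/N+o(1)$. Only $o(J)$ patches
meet the cone over $\partial\cC$. Each contributes $O(\delta)$, so we discard their channels as well.

Consider any other patch, and put $t_j=t\one_\cC(\bn_j)$. After passing to a sublattice of $\cL$, we
can choose $\bn_j'$ within $\delta^2$ of $\bn_j$ such that $2\bn_j'\in\cL^*$. Compress $\Pi Q\Pi$ to
the patch and write the momenta as $\pm\bn_j'+M_j(\eta,s)$. This produces a periodic operator on two
branches. By \eqref{eq:flat}, it satisfies the hypotheses of Lemma~\ref{lem:stable} with
$\xi'=\xi_0/\delta$ and $\theta=o(1)$. For a channel $K$ of this patch, the direction of $K$ is
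within $O(w)$ of $\pm\bn_j$. Its own transverse coordinate can thus be chosen to be a linear function
$\pi_K$ of the patch coordinates that differs from $\eta$ by $o(1)$. The channels $K$ and $-K$
contribute equally, which accounts for the factor $2$ in \eqref{eq:planar}. The kinetic energies of
the disjoint patches add up to at most $\cT^\Lambda$. Hence
\[
 \delta^{-2}\cF^t(Q)\ge\delta\sum_j\inf\cE^{t_j}_{\Lambda,N}
 -\frac C{\log\Lambda}-\frac{C_\Lambda}N-o(1).
\]
Now use \eqref{eq:scaling}, the relation $JN^2\delta\to2\pi$, and the fact that the fraction of the
$\bn_j$ lying in $\cC$ tends to $|\cC|$.
\end{proof}

\section{The matching trial state}\label{sec:trial}
\begin{proposition}[Matching trial bound]\label{prop:trial}
For all large $\Lambda$,
\[
 \liminf_{k\to\infty}\frac{\cG(\lambda)}{\delta^2}
 \ge2\pi\limsup_{N\to\infty}c(\Lambda,N)-\frac C{\log\Lambda}.
\]
\end{proposition}

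Fix $\Lambda$, a large $N$, and a planar state $Q$ with generic lattice whose energy is within $1$ of
the infimum. It has finitely many nonzero channels. By \eqref{eq:planar-coercive} and
\eqref{eq:core-b},
\begin{equation}\label{eq:Qbounds}
 \sum_K\int(1+\se_0)|u_K|^2\le CN^2\log\Lambda,\qquad
 \sum_K\|\ell_K\|_2^2\le CN^2\log^2\Lambda .
\end{equation}
In this section $o(1)$, $O(\cdot)$, and $C_Q$ may depend on $Q$.

\subsection{The gap function and the tail}
Let $U^g$ be convolution with $\sU_0\one_{\{|\zeta|\le g\}}$. By \eqref{eq:U} and radial monotonicity,
the $L^1$ norm and the total variation of $\sU_0\one_{\{|\zeta|>g\}}$ tend to zero as $g\to\infty$. Hence
$(1+|y|)|U-U^g|\to0$ uniformly in $y$. Choose $g=g(\Lambda)$ such that
$\|U^{-1/2}(U-U^g)\|^2\le\log^{-3}\Lambda$, and set $\Delta_K=U^g\ell_K$. These functions of $\eta$ are
bounded and compactly supported. By \eqref{eq:Qbounds} and \eqref{eq:core-c}, we have
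$\sum_K\|\Delta_K\|_2^2\le CN^2$ and
\begin{multline}\label{eq:dual}
 \sum_K\Bigl[\Bigl\langle\Delta_K,\Bigl(U^{-1}+2\log\Bigl(1+\frac v\Lambda\Bigr)\Bigr)\Delta_K\Bigr\rangle
 -2\re\langle\Delta_K,\ell_K\rangle\Bigr]\\
 \le-\sum_K\langle\ell_K,U\ell_K\rangle+\frac{CN^2}{\log\Lambda}.
\end{multline}

Let $\sD$ be the self-adjoint operator that exchanges the branches and has $+-$ channels
$\Delta_K(\eta)$. Its legs satisfy $|\eta_i|\le N/2+g$. We claim that
\begin{equation}\label{eq:Dnorm}
 \|\sD\|\le4\Lambda/\log\Lambda .
\end{equation}
Let $\Pi^{\rm pl}$ be the indicator of the window and $S_\theta$ the shift of $s$ by $\theta$. The
operator with channels $\ell_K$ is $\int S_\theta Q^{+-}S_\theta^*\dd\theta$. Its norm is at most
$2\Lambda$, by Schwarz's inequality and $\int S_\theta\Pi^{\rm pl}S_\theta^*\dd\theta\le2\Lambda$.
Applying $U^g$ integrates unitary conjugates of this operator against a measure of mass at most
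$2/\log\Lambda$. This proves \eqref{eq:Dnorm}.

Put $\varphi(z)=\cos(\omega\log z)$ for $1\le z\le e^L$, and $\varphi=0$ elsewhere. Define
\[
 B=2\varphi(\pl)\int_0^\infty e^{-\theta|\pl|}\one_{\{\pl>\Lambda\}}\,\sD\,
 \one_{\{\pl<-\Lambda\}}e^{-\theta|\pl|}\dd\theta .
\]
By \eqref{eq:legs}, the $+-$ channels of $B+B^*$ are
\[
 u_K^{\rm tail}=\frac{\Delta_K(\eta)}{|\bar s|}\,\varphi(|\bar s|\pm v)\,\one_{\{|\bar s|>\Lambda+v\}},
\]
where $\pm$ is the sign of $|\eta|^2+\sigma$. The integral formula gives $\|B\|\le\|\sD\|/\Lambda\le1/2$.
It also shows that $|\pl|^{1/2}B$ and $B|\pl|^{1/2}$ have norm at most $C\|\sD\|\Lambda^{-1/2}$. Since
$\tau(B^*B)\le CN^2/\Lambda$, it follows from \eqref{eq:Dnorm} that
\begin{equation}\label{eq:quartic}
 \tau\bigl(|\pl|\,[(BB^*)^2+(B^*B)^2]\bigr)\le\frac{CN^2}{\log^2\Lambda}.
\end{equation}
Set
\[
 Q'=Q+B+B^*+a(BB^*)-a(B^*B).
\]
The added terms live on $|\pl|>\Lambda$, and so they are orthogonal to $Q$. The polar decomposition of $B$
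and \eqref{eq:block} give $0\le\one_{\{\pl<0\}}+Q'\le1$. The operator $Q'$ has finitely many nonzero
channels. Those of its $+-$ block are $u_K+u_K^{\rm tail}$.

Take a covering of side $N+2g+1$. Since $we^L<1$, its boxes contain all legs of $Q'$. Let $\gamma$ be the
copy of $\one_{\{\pl<0\}}+Q'$ on every patch, and let $\gamma=P$ elsewhere. Periodicity and particle number
will be adjusted at the end.

\subsection{The energy of one patch}
We use \eqref{eq:flat} and \eqref{eq:xi}. On a box, $\one_{\{\pl<0\}}$ differs from $P$ only on a bounded
set of $(\eta,s)$ of measure $o(1)$. On the window, $\xi/\delta\to\pl$ uniformly. On the legs of $B$, the
function $\xi$ has the sign of $\pl$, and $|\xi|/\delta=W(\pl)(1+O(\omega^2))$. In the exchange term keep
only the channels that connect the two boxes of a patch. Their wave vectors differ from patch to patch. We
evaluate them by \eqref{eq:fibre} with third axis $\bn_j$, which is allowed because $V$ is rotation
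invariant. By \eqref{eq:quartic}, one patch contributes to $\delta^{-3}(\tau(\xi(\gamma-P))-\lambda X(\gamma-P))$
at most
\begin{equation}\label{eq:patch}
 \tau(\pl Q)+2\sum_K\Bigl[\int\widetilde W|u^{\rm tail}_K|^2
 -\int\cV_{|y|}[\hat u_K+\hat u_K^{\rm tail}]\dd y\Bigr]+\frac{CN^2}{\log^2\Lambda}+o(1).
\end{equation}
Here $\widetilde W=W(s)+O(1)$ is the mean of $W(\pl)$ over the legs. The relative error $O(\omega^2)$ has
contributed $O(\omega^2L)=o(1)$.

Fix $K$ and write
\[
 u+u^{\rm tail}=\Delta(\eta)\Psi(s)+u',\qquad
 \Psi(s)=\frac{\varphi(|s|)}{|s|}\one_{\{|s|>\Lambda\}} .
\]
Then $u'$ has bounded support in $\eta$, satisfies $|u'|\le C_Q(1+s^2)^{-1}$, and converges pointwise as
$k\to\infty$. Since $\varphi\to1$ pointwise, dominated convergence gives
\begin{align}
 \int\widetilde W|u^{\rm tail}|^2-\int W|\Delta\Psi|^2
 &\longrightarrow-2\int\log\Bigl(1+\frac v\Lambda\Bigr)|\Delta|^2\dd\eta,\label{eq:lim1}\\
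 \int u'\dd s&\longrightarrow\ell-2\log\Bigl(1+\frac v\Lambda\Bigr)\Delta .\label{eq:lim2}
\end{align}
Put $r=(|y|^2+\Lambda^{-3/2})^{1/2}$, so that $1/U=2\log(\Lambda r)$. Monotonicity and positivity of $\cV_r$
imply
\[
 \cV_{|y|}[\hat\Delta\Psi+\hat u']\ge|\hat\Delta|^2\cV_r[\Psi]
 +2\re\overline{\hat\Delta}\int\Sigma_r(s)\hat u'\dd s,
\]
where $\Sigma_r(s)=\frac{\omega^2}2\int\sK_0(rw|s-s'|)\Psi(s')\dd s'$. This function is bounded uniformly in
$r\ge\Lambda^{-3/4}$, $s$, and $k$. It tends to $1$ pointwise, because
$\omega^2\int_0^L(L-x)\cos\omega x\dd x=1$. After integration over $y$, the mixed term thus converges to
$2\re\langle\Delta,\cdot\rangle$ evaluated on the right side of \eqref{eq:lim2}.

It remains to treat $\Psi$. Let $x_0=\log\Lambda$. By \eqref{eq:beta},
\[
 \int W\Psi^2\dd s=L-2x_0+2\beta_0+o(1).
\]
We have $\sK_0(z)\ge\log(2e^{-\gamma_{\rm E}}/z)$ for all $z>0$, and
$\frac12\log|s^2-s'^2|\le\log\max\{|s|,|s'|\}$. Since $\Psi$ is even and nonnegative,
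\begin{align*}
 \cV_r[\Psi]&\ge\frac{\omega^2}2\iint\Psi(s)\Psi(s')\log\frac S{\max\{|s|,|s'|\}}\dd s\dd s'\\
 &=2\int_{x_0}^L(\sin\omega x-\sin\omega x_0)^2\dd x+2(\beta_0-\log r)(1-\sin\omega x_0)^2\\
 &=L-4x_0+2\beta_0-2\log r+o(1)(1+|\log r|).
\end{align*}
The terms of order $L$ cancel, leaving
$\int W\Psi^2-\cV_r[\Psi]\le1/U+o(1)(1+|\log r|)$. Note that
$\int|\log r|\,|\hat\Delta|^2\dd y<\infty$, by the choice of $U^g$. Combine this with \eqref{eq:lim1} and
\eqref{eq:lim2}. The upper limit of the bracket in \eqref{eq:patch} is at most the bracket in
\eqref{eq:dual}. Hence \eqref{eq:patch} is at most
\begin{equation}\label{eq:patch-final}
 \cE_{\Lambda,N}(Q)+\frac{CN^2}{\log\Lambda}+o(1).
\end{equation}

\subsection{Hartree energy, periodicity, and particle number}
\begin{proof}[Proof of Proposition~\ref{prop:trial}]
A channel connecting the two boxes of a patch has $|K|\ge1$ and $|\int\tr\gamma_K|=O(\delta^2L)$. The
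Hartree energy of all these channels is $O(\lambda J\delta^4L^2)=O(\delta^3)$. A channel $K\ne0$ inside one
box has a nonzero transverse part, because the lattice is generic. Thus $|K|\ge w/C_Q$. Rotate each frame
about its axis by a tiny generic angle, so that these wave vectors differ from patch to patch. Each such
channel has $|\int\tr\gamma_K|=O(\delta^2)$. Their total Hartree energy is therefore
$O(\lambda J\delta^4/w^2)=o(\delta^2)$.

For fixed $k$, the finitely many energy terms that we have retained depend continuously on the $\bn_j$ and
$M_j$. After an arbitrarily small change of these data, the $\bn_j$ are rational and the $M_j$ map the planar
dual lattice into $\mathbb Q^3$. Then $\gamma$ is periodic. By \eqref{eq:patch-final},
\begin{equation}\label{eq:trialF}
 \limsup_{k\to\infty}\frac{\cF(\gamma-P)}{\delta^2}\le
 \frac{2\pi}{(N+2g+1)^2}\Bigl[-N^2c(\Lambda,N)+1+\frac{CN^2}{\log\Lambda}\Bigr].
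\end{equation}

Finally, $\tau(\gamma-P)=O(J\delta^2)$, so $\gamma$ has Fermi momentum $\varkappa=1+O(\delta)$. For small
$\lambda$, the energy of a Fermi sea is a convex function of its trace near $\tau(P)$, with derivative $\mu$
there. By \eqref{eq:F} and a dilation,
\[
 \varkappa^5\cG(\lambda/\varkappa)\ge-\cF(\gamma-P).
\]
The function $\cG$ is a supremum of affine functions of $\lambda$, is nonnegative, and vanishes at
$\lambda=0$. It is therefore nondecreasing. Given $\lambda$, carry out the construction at the coupling
$\lambda_1=\lambda(1-L^{-2})$. Then $\lambda_1/\varkappa\le\lambda$, while $\delta$ changes only by a factor
$1+o(1)$. The proposition follows from \eqref{eq:trialF} on letting $N\to\infty$.
\end{proof}

\section{The exact asymptotics and the distribution of the waves}\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:lower} with all $t_K=0$ and let $N\to\infty$. Together with
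Proposition~\ref{prop:trial}, this gives
\begin{multline*}
 2\pi\limsup_{N\to\infty}c(\Lambda,N)-\frac C{\log\Lambda}
 \le\liminf_{k\to\infty}\frac\cG{\delta^2}\\
 \le\limsup_{k\to\infty}\frac\cG{\delta^2}
 \le2\pi\liminf_{N\to\infty}c(\Lambda,N)+\frac C{\log\Lambda}.
\end{multline*}
The middle terms do not depend on $\Lambda$. Letting $\Lambda\to\infty$ proves the existence of $\fc$ and
\eqref{eq:target}. Lemma~\ref{lem:positive} shows that $0<\fc<\infty$. The stated constant results from
$D_{\rm HF}=3k^2\cG/(4\pi q)$ and
$\delta^2=16e^{-1-4\gamma_{\rm E}-3\pi^2/4}e^{-2\pi^{3/2}\sqrt k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waves}]
Approximate minimizers satisfy $\cF(Q)=-(2\pi\fc+o(1))\delta^2$. Insert this into
Proposition~\ref{prop:lower}, and let $N\to\infty$ and then $\Lambda\to\infty$:
\begin{equation}\label{eq:response}
 \limsup_{k\to\infty}\frac\lambda{L\delta^2}\sum_Kt_KX_K(Q)\le2\pi\fc|\cC|\,(e^{2t}-1).
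\end{equation}
Choose $t_K=t\one_\cC(K/|K|)$ for $K\ne0$, and $t_0=0$. Divide by $t$ and let $t\to0$ from either side. We obtain
\[
 \frac\lambda{L\delta^2}\sum_{K/|K|\in\cC}X_K(Q)\longrightarrow4\pi\fc|\cC| .
\]
For $\cC=\mathbb S^2$ this says $x=(2L+o(L))D_{\rm HF}$. Since $x_K=x_{-K}$, general $\cC$ gives the
equidistribution of the directions.

Next take $t=0$ in \eqref{eq:response}, with $t_K=1$ on the set of waves in (i) or (ii) and $t_K=0$ elsewhere.
Both choices are admissible, because $\delta$ is a constant multiple of $e^{-\pi^{3/2}\sqrt k}$. This proves
(i) and (ii). Statement (i) also completes the proof of weak convergence.

For (iii), return to the original units. A dual lattice vector is determined by its scalar products with the
generators, so at most $(1+kd_k)^3$ of them have length at most $3k$. By (i) and (ii), this number is not
$o(1/\delta)$ along any subsequence.
\end{proof}

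\section{The unrestricted corrected Hartree--Fock problem}\label{sec:CHF}
\begin{proof}[Proof of Theorem~\ref{thm:CHF}]
We use Hartree units and \cite[Theorems~3.2 and~5.3]{S}. These state that the translation-invariant,
spin-symmetric problem has a unique minimizer $n(p)$, which is continuous with $0<n<1$. With
$z=\sqrt{n(1-n)}$, it satisfies
\[
 \tfrac12p^2-Vn-\mu=E\,(1-2n),\qquad Vz=2Ez,
\]
for a constant $\mu$ and a function $0<E\le C_k(1+p^2)$. For a state $\gamma$ of the same density put
$h=\gamma-n$ and $f=\sqrt{\gamma(1-\gamma)}-z$. Then
\begin{equation}\label{eq:circle}
 h^2+f^2=h-nh-hn-zf-fz .
\end{equation}
Multiply by $E$, take the trace, and expand the two exchange terms. All quantities are finite because the
kinetic energy is finite, and we obtain
\[
 \cE_{\rm CHF}(\gamma)-\cE_{\rm CHF}(n)=\tau(Eh^2)-X(h)+\tau(Ef^2)-X(f)+H(\gamma).
\]
The equation $Vz=2Ez$ gives the ground state representation
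\[
 \langle u,(2E-V)u\rangle=\frac1{4\pi^2}\iint\frac{z(p)z(p')}{|p-p'|^2}
 \Bigl|\frac{u(p)}{z(p)}-\frac{u(p')}{z(p')}\Bigr|^2\dd p\dd p'\ge0 .
\]
Since $V$ commutes with translations in $p$, we have $V\le2E(\cdot\pm K/2)$ for both signs and every $K$. By
\eqref{eq:parseval}, $X(h)\le\tau(Eh^2)$ and $X(f)\le\tau(Ef^2)$. Thus $n$ is a minimizer.

In the case of equality, $h_K$ is a constant matrix times $z(\cdot+K/2)$, and also a constant matrix times
$z(\cdot-K/2)$. If $K\ne0$ and $h_K\ne0$, then $z(\cdot+K)$ is a multiple of $z$. This is impossible for a
positive function in $L^2$. Hence $h=h_*z$, and likewise $f=f_*z$, with constant matrices $h_*,f_*$. Now
\eqref{eq:circle} reads $h_*(1-2n)=(h_*^2+f_*^2+2f_*)z$. Along a sequence of momenta with $n\to0$, this gives
$h_*=0$.
\end{proof}

\section{The thermodynamic limit and comparison with earlier results}\label{sec:comparison}
\subsection{Finite systems}
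Consider a cubic torus of side $R$ with the zero-mean periodic Coulomb potential, as in~\cite{GHL}. Let $e_R(k)$
be the minimal Hartree--Fock energy per particle over density matrices $0\le\gamma\le1$ of density $qk^3/6\pi^2$.

\begin{proposition}[Thermodynamic limit]\label{prop:torus}
For every $k>0$, we have $e_R(k)\to e_{\rm HF}(k)$ as $R\to\infty$.
\end{proposition}
\begin{proof}
A density matrix on the torus is a matrix indexed by $(2\pi/R)\mathbb Z^3$ and spin. Use it as the Bloch matrix
for every quasi-momentum in $[-\pi/R,\pi/R)^3$. The resulting periodic state has the same density and Hartree
energy. Its kinetic energy per particle is larger by $\pi^2/2R^2$. In each channel, the lattice kernel $|m|^{-2}$,
with value $0$ at $m=0$, is replaced by its average over a pair of unit cells. The difference is $O(|m|^{-4})$ and
hence summable, as in the proof of \cite[Proposition~4.4]{S}. By Young's inequality and
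$\tau(\gamma^2)\le\tau(\gamma)$, the exchange energy per particle changes by $O(1/R)$. Thus
$\liminf e_R\ge e_{\rm HF}$.

Conversely, let $\gamma$ be a periodic state. Choose linear maps tending to the identity that carry its dual
lattice into $(2\pi/R)\mathbb Z^3$. Deform $\gamma$ accordingly, and average its Bloch matrices over the momentum
cells. This gives density matrices on the tori. Their densities, kinetic energies, and Hartree energies converge to
those of $\gamma$. Each channel converges in $L^2$, so by Fatou's lemma the lower limit of the exchange terms is at
least $X(\gamma)$. The error in the density is removed by a convex combination, of weight $o(1)$, with the empty
state or a larger Fermi sea. Hence $\limsup e_R\le e_{\rm HF}$.
\end{proof}

For integer particle numbers, Lieb's variational principle~\cite{Lieb} shows that Slater determinants give the
same limit.

\subsection{The correlation scales}
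For $q=2$, the Seitz radius is $r_s=(9\pi/4)^{1/3}/k$. All known estimates then have the form
$r_s^{-2}e^{-\alpha/\sqrt{r_s}}$, up to a constant factor.

\begin{center}
\begin{tabular}{@{}lrl@{}}
\toprule
Gain over the Fermi sea & $\alpha$ & Source\\
\midrule
Upper bound for Hartree--Fock & $2.46$ & \cite{GHL}\\
Corrected Hartree--Fock & $7.71$ & \cite{S} and Theorem~\ref{thm:CHF}\\
Hartree--Fock & $15.43$ & Theorem~\ref{thm:main}\\
One optimized wave & $23.14$ & \cite{DBBH}\\
\bottomrule
\end{tabular}
\end{center}

In units of $k^2$, the Hartree--Fock gain is asymptotically a constant times the square of the CHF gain. In CHF, one
order parameter extends coherently over the whole Fermi sphere and opens a gap of order $w$. In Hartree--Fock theory,
curvature confines each wave to a cap of width $w$ and reduces the gap to $w^2$. A single cap then gains of order $w^6$,
and the $w^{-2}$ caps together gain of order $w^4$.

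\subsection{Scope}
The constant $\fc$ is characterized variationally, and we have not evaluated it in closed form. Doing so amounts to
finding the best arrangement of waves in the planar problem. We do not claim that this problem has a periodic minimizer.
Theorem~\ref{thm:waves} concerns the distribution of the waves on macroscopic parts of the sphere, not their pattern on
the scale $w$. Finally, all results concern the Hartree--Fock and CHF functionals. The many-body ground state is expected
to screen the Coulomb interaction at distances far shorter than those used here, and nothing is asserted about density
waves in that state.

\end{document}
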